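\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calU}{\mathcal U}
\newcommand{\op}{\operatorname}
\newcommand{\oa}[1][g]{\overline{\calA}_{#1}}
\newcommand{\Sat}{\calA_g^{\op{Sat}}}
\newcommand{\Perf}{\calA_g^{\op{Perf}}}
\newcommand{\Eff}{\op{Eff}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\ch}{\op{ch}}
\newcommand{\rk}{\op{rk}}
\newcommand{\pf}{\mathrm{perf}}

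\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Cones of effective cycles on $\calA_g^{\op{Sat}}$]{On the cones of effective cycles on the Satake compactification of $\calA_g$}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In every positive characteristic, and for all $g>2k$, we determine the cone of effective $k$-cycles on the Satake compactification of $\calA_g$. It is simplicial and independent of $g$, and its rays are families of supersingular abelian varieties over Lagrangian Schubert varieties. This amounts to finding all universal linear inequalities between the Chern numbers of the Hodge bundle, which we also do without a polarization. Over $\CC$ we show that the inequalities given by curvature are the only universal ones for $k\le4$, but not for any $k\ge20$.
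\end{abstract}

\maketitle

\section*{Introduction}

The $k$-dimensional subvarieties of a projective variety $Y$ span a convex cone $\Eff_k(Y)$ in the real vector space of $k$-cycles modulo homological equivalence. Classes in its closure are called \emph{pseudoeffective}, and a class of codimension $k$ is called \emph{nef} if it is non-negative on this cone. Apart from curves and divisors, there are few varieties of general type for which these cones are known.

For the moduli space $\calA_g$ of principally polarized abelian varieties, Shepherd-Barron \cite{SB} found the cone of curves of the perfect cone compactification $\Perf$, and the answer does not depend on $g\ge 2$. Grushevsky and Hulek \cite{GH} began the study of higher dimensional cycles by constructing five extremal effective surfaces in genus $3$. They also raised the question of whether, for each fixed $k$, the cones stabilize as $g$ grows. Here we study this question, for all $k$, on the Satake compactification $\Sat$. In positive characteristic we answer it and compute the stable cone.

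For $g>2k$ the class of a $k$-cycle on $\Sat$ is given by the Chern numbers of the Hodge bundle $\EE$. So the problem is to find all inequalities between these numbers, as Fulton and Lazarsfeld \cite{FL} did for ample vector bundles. Over $\CC$ the curvature of $\EE$ supplies many inequalities. In characteristic $p$ the determinant of $\EE$ is still nef \cite{MB85,FC}, but $\EE$ is not: Moret-Bailly \cite{MB81} found a family over $\PP^1$ with $\EE=\calO(p)\oplus\calO(-1)$. Substitutes for nefness have been studied over curves by Yuan \cite{Yuan} and Cheng \cite{Cheng}, and for automorphic bundles by Alexandre \cite{Ale}, while Cooper and Goldring \cite{CG} studied the effectivity of the Chern classes of $\EE$. We are not aware of an earlier description of the possible Chern numbers in any dimension $k\ge3$.

\smallskip
We work over an algebraically closed field $\Bbbk$, and denote by $\oa$ a smooth projective toroidal compactification. Let $\Lambda=\RR[\lambda_1,\lambda_2,\dots]=\RR[\ch_1,\ch_2,\dots]$ be the graded ring of polynomials in Chern classes. Unless another bundle is named, we evaluate its elements on $\EE$, so that $\lambda_i=c_i(\EE)$. The even components $\ch_2,\ch_4,\dots$ vanish on $\oa$, see \cite{EV02}, and we let $\Gamma$ be the quotient of $\Lambda$ by these. The degree $k$ part $\Gamma_k$ has a basis indexed by the strict partitions $\nu=(\nu_1>\nu_2>\cdots)$ of $k$, given by Schur's $Q$-polynomials
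$$
Q_{a,b}=\lambda_a\lambda_b+2\sum_{i=1}^b(-1)^i\lambda_{a+i}\lambda_{b-i},\qquad Q_\nu=\op{Pf}\,(Q_{\nu_i,\nu_j})_{i<j}.
$$
Here a zero is appended to $\nu$ if its length is odd. For a prime $p$ we denote by $f\mapsto f^{(p)}$ the ring automorphism of $\Lambda$, and of $\Gamma$, given by
$$
\ch_r\longmapsto \frac{\ch_r}{p^r-1}\qquad(r\ge1).
$$

\begin{thm}[Main theorem]\label{thm:main}
Let $\op{char}\Bbbk=p>0$ and $k\ge1$, and let $\mu,\nu$ run through the strict partitions of $k$.
\begin{enumerate}
\item For every $g$, the classes $Q_\nu^{(p)}$ are nef on $\oa$.
\item For $g\ge2k$ there are complete $k$-dimensional subvarieties $S_\nu$ of the supersingular locus of $\calA_g$ such that $Q^{(p)}_\nu.S_\nu>0$ and $Q_\mu^{(p)}.S_\nu=0$ for $\mu\ne\nu$. Thus $f\in\Gamma_k$ is nef on $\oa$ if and only if it is a non-negative combination of the $Q_\nu^{(p)}$.
\item For $g>2k$ the cone of effective $k$-cycles on the Satake compactification is the closed simplicial cone
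$$
\Eff_k(\Sat)=\bigoplus_\nu\RR_{\ge0}\,S_\nu .
$$
\end{enumerate}
\end{thm}

For example, $Q_3=\frac16\ch_1^3+2\ch_3$ and $Q_{2,1}=\frac16\ch_1^3-4\ch_3$. Hence every threefold $X\subset\oa$ meeting $\calA_g$ satisfies
$$
-\frac{p}{2(p-1)^2}\ \le\ \frac{\lambda_3.X}{\lambda_1^3.X}\ \le\ \frac14+\frac{p}{4(p-1)^2},
$$
and both bounds are attained for $g\ge6$.

If no principal polarization is required, the answer is given by the ordinary Schur polynomials $\Delta_\alpha=\det(\lambda_{\alpha_i+j-i})$.

\begin{thm}\label{thm:unpolarized}
Let $\op{char}\Bbbk=p>0$ and $f\in\Lambda_k$. Then $f(\EE).X\ge0$ for all abelian schemes over $k$-dimensional projective varieties $X$ if and only if $f$ is a non-negative combination of the $\Delta_\alpha^{(p)}$, where $\alpha$ runs through all partitions of $k$.
\end{thm}

A $k$-dimensional subvariety $X\subset\oa$ defines a linear form $[X]\in\Gamma_k^*$, and we write $\calC_k(g)$ for the convex cone spanned by these forms. As $p\to\infty$ we have $p^kQ_\nu^{(p)}\to Q_\nu$. So the cones of the main theorem converge to the \emph{Schubert cone}
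$$
\Sigma_k=\{\rho\in\Gamma_k^*:\ \rho(Q_\nu)\ge0\ \text{for all }\nu\}.
$$
Over $\CC$ the inclusion $\calC_k(g)\subseteq\Sigma_k$ follows from classical results of Kostant and Mumford, and one might expect equality for large $g$. This holds in low dimension, but is false in general.

\begin{thm}\label{thm:complex}
Let $\Bbbk=\CC$.
\begin{enumerate}
\item If $k\le4$ and $g>k$, then $\calC_k(g)=\Sigma_k$.
\item For every $k\ge20$ there is an $\varepsilon_k>0$ such that, for all $g$ and all $k$-dimensional subvarieties $X\subset\oa$,
\begin{equation}\label{eq:gap}
\bigl(\lambda_k+(\lambda_2\lambda_3-2\lambda_1\lambda_4+2\lambda_5)\lambda_1^{k-5}\bigr).X\ \ge\ \varepsilon_k\,\lambda_1^k.X .
\end{equation}
In particular the ray of $\Sigma_k$ indexed by $(k-1,1)$ is not in the closure of $\bigcup_g\calC_k(g)$.
\end{enumerate}
\end{thm}

Inequality \eqref{eq:gap} does not hold pointwise for the Chern forms of the Hodge metric. It also fails in every sufficiently large characteristic, for $X=S_{(k-1,1)}$.

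\begin{rem}\label{rem:credit}
The idea behind the main theorem is that the cokernel of the $n$-th power of Frobenius on crystalline cohomology is numerically $F^*\EE+\dots+F^{n*}\EE$, while it is a quotient of a module that does not depend on $n$. This cokernel is a module over the Witt vectors, and we degenerate it to a vector bundle. The towers of lattices we use are those of the Witt vector affine Grassmannian \cite{Zhu,BS}, and the ring that interpolates between Witt vectors and power series is taken from Bando \cite{Bando}. The $S_\nu$ come from Moret-Bailly's construction; for higher dimensional versions of it and their Hodge bundles see \cite{LO,RS,vdGH}. The proof of \eqref{eq:gap} follows Bogomolov's strategy \cite{Bog} of playing instability against a vanishing theorem. It combines this with a pointwise study of Chern forms, in the spirit of Bryant \cite{Bry} and Keel--Sadun \cite{KS}.
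\end{rem}

\subsection*{Outline of the paper}
In Section~\ref{sec:numbers} we collect the Schubert calculus we need and identify $\Eff_k(\Sat)$ with $\calC_k(g)$. Section~\ref{sec:dieudonne} introduces the Dieudonn\'e module on $\oa$, and Section~\ref{sec:nef} contains the degeneration argument. In Section~\ref{sec:rays} we construct the $S_\nu$ and prove Theorems~\ref{thm:main} and~\ref{thm:unpolarized}. The next three sections are over $\CC$. In Section~\ref{sec:curvature} we express Chern numbers in terms of tangent spaces and settle the case $k\le4$. In Section~\ref{sec:line} we show that one large Chern number forces $\EE$ to contain a very positive line bundle, and in Section~\ref{sec:gap} we deduce \eqref{eq:gap}. Section~\ref{sec:further} discusses what we leave open.

\section{The Chern numbers of the Hodge bundle}\label{sec:numbers}

We use the compactifications over $\ZZ$ of Faltings and Chai \cite{FC}. Under a surjective morphism of projective varieties, every subvariety of the target is the image of a subvariety of the same dimension. Hence $\calC_k(g)$ does not change if we refine the cone decomposition or add a level structure prime to the characteristic, and we will do so freely.

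We need the following facts, which hold in every characteristic, see \cite[Ch.~12 and 14]{Ful} and \cite[Sec.~6]{Pra}. Let $\calS$ and $\calU$ be the universal subbundle and quotient bundle on a Grassmannian. The Schubert classes are the $\Delta_\alpha(\calU)$ or, with transposed labels, the $\Delta_\alpha(\calS^\vee)$. On a Lagrangian Grassmannian we have $\calU=\calS^\vee$, and the Schubert classes are the $Q_\nu(\calU)$. All Schubert classes are nef. On $G(k,2k)$ every partition of $k$ occurs, on $LG(k,2k)$ every strict partition of $k$ occurs, and in both cases the $k$-dimensional Schubert varieties form the dual basis. Finally, in $\Gamma$ we have the Chevalley formula
\begin{equation}\label{eq:chevalley}
\lambda_1Q_\nu=\sum_\mu e_\mu Q_\mu .
\end{equation}
Here $\mu$ runs through the strict partitions obtained by adding a box to $\nu$, with $e_\mu=1$ if the box starts a new row and $e_\mu=2$ otherwise.

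Let $\pi:\oa\to\Sat$ be the contraction. In characteristic $p$, homological equivalence refers to $\ell$-adic homology for a prime $\ell\ne p$.

\begin{prop}\label{prop:homology}
Let $g>2k$ and let $Z$ be a $k$-cycle on $\oa$. Then $\pi_*Z$ is homologically trivial if and only if $[Z]=0$ in $\Gamma_k^*$. Thus $\pi_*Z\mapsto[Z]$ identifies $\Eff_k(\Sat)$ with $\calC_k(g)$.
\end{prop}

\begin{proof}
We have to show that $\pi^*H^{2k}(\Sat)$ is the span of the monomials of degree $k$ in the $\lambda_i$. First let $\Bbbk=\CC$. By Goresky and Pardon \cite{GP}, each $\lambda_i$ is the pullback of a cohomology class on $\Sat$, which gives one inclusion. By Charney--Lee \cite{CL83} and Chen--Looijenga \cite[Lem.~1.1, Thm.~1.2]{CL17}, in degrees less than $g$ the cohomology of $\Sat$ is freely generated by classes of weight $0$ and by lifts of $\ch_1,\ch_3,\dots$, and that of $\calA_g$ is freely generated by $\ch_1,\ch_3,\dots$. Since $H^{2k}(\oa)$ is pure of weight $2k$, the image of $\pi^*$ has dimension at most $\dim\Gamma_k$. The span of the monomials has dimension $\dim\Gamma_k$, so the two are equal.

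Each $\calA_h$ is the complement of a relative normal crossing divisor in a smooth proper stack over $\ZZ$. So its cohomology with compact support forms a lisse sheaf on $\op{Spec}\ZZ[1/\ell]$. Since $\Sat$ is stratified by the coarse spaces of the $\calA_h$, its cohomology is lisse as well. Thus $\pi^*$ is a map of lisse sheaves, the monomials are sections of its target, and the claim passes to all characteristics.
\end{proof}

\section{The Dieudonn\'e module on $\oa$}\label{sec:dieudonne}

In this section and the next two, $\op{char}\Bbbk=p>0$ and $F$ is the absolute Frobenius. For $Y$ of finite type over $\Bbbk$, let $Y_\pf$ be its perfection. Any finite diagram of vector bundles on $Y_\pf$ comes from $Y$ after pullback by a power of $F$. Since $F^*$ multiplies $\ch_r$ by $p^r$, vector bundles on $Y_\pf$ have well-defined rational Chern classes on $Y$. We write $W(\calO)$ for the sheaf of Witt vectors on a perfect scheme. It has no $p$-torsion, and $W(\calO)/p=\calO$.

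\begin{df}
A \emph{Dieudonn\'e module} on $Y$ with Hodge bundle $E$ is a locally free $W(\calO)$-module $M$ of finite rank on $Y_\pf$, together with an injective linear map $\varphi:F^*M\to M$ whose cokernel is killed by $p$ and is isomorphic to the vector bundle $F^*E$. It is \emph{symplectic} if $M$ carries a perfect alternating pairing whose pullback by $\varphi$ is $p$ times the induced pairing on $F^*M$.
\end{df}

In the symplectic case $\rk M=2\rk E$. Dieudonn\'e modules can be pulled back along any morphism. The first crystalline cohomology of an abelian scheme is a Dieudonn\'e module with Hodge bundle $\EE$, and a principal polarization makes it symplectic \cite{BBM}. We need this along the boundary too.

\begin{lm}\label{lm:boundary}
A smooth toroidal compactification with level structure $n\ge3$ prime to $p$ carries a symplectic Dieudonn\'e module with Hodge bundle $\EE$.
\end{lm}

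\begin{proof}
Over $W(\Bbbk)$, the first de Rham cohomology of the universal abelian scheme extends to a vector bundle $\HH$ on the compactification. It has a logarithmic connection and a horizontal perfect alternating pairing, and $\EE\subset\HH$ is a Lagrangian subbundle. Moreover $\HH$ is the relative logarithmic de Rham cohomology of a log smooth compactification of the universal family, see \cite[Ch.~VI]{FC} and \cite[Thm.~2.15, Prop.~6.9]{Lan}. By the comparison with log crystalline cohomology \cite[Sec.~6]{Kato}, Frobenius extends across the boundary, so that $\HH$ is a logarithmic $F$-crystal. For another construction see \cite[Sec.~1]{MP}.

For an affine open $\op{Spec}R$ of the perfection, lift the log structure to $W(R)$ by the Teichm\"uller map. This is compatible with Frobenius. Evaluating the crystal on $W(R)$ gives a locally free module $M$ with $M/pM=\HH$, a perfect alternating pairing, and a map $\varphi:F^*M\to M$. Over the interior, $\varphi$ multiplies the pairing by $p$, and $\varphi\bmod p$ kills $F^*\EE$. By density both statements hold everywhere.

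The first statement says that the adjoint of $\varphi$ is $p\varphi^{-1}$. So $\varphi$ is injective, and its cokernel is killed by $p$ and has dimension $g$ at every point. As the base is reduced, the cokernel is a vector bundle. The image of $\varphi\bmod p$ is then a Lagrangian subbundle of $\HH$, and by the second statement it is isomorphic to $F^*(\HH/\EE)=F^*\EE^\vee$. The cokernel is the dual bundle $F^*\EE$.
\end{proof}

\section{The nef classes in characteristic $p$}\label{sec:nef}

Let $X$ be a projective variety of dimension $k$, and let $(M,\varphi)$ be a Dieudonn\'e module on $X$ with Hodge bundle $E$. The point of the following proposition is that $K$ does not depend on $m$.

\begin{prop}\label{prop:key}
There is a vector bundle $K$ on $X_\pf$ such that for all $m\ge1$ the bundle
$$
V_m=F^*E\oplus F^{2*}E\oplus\dots\oplus F^{2m*}E\oplus K^{\oplus m}
$$
satisfies $\Delta_\alpha(V_m).X\ge0$ for all partitions $\alpha$ of $k$. If $M$ is symplectic, there is a $K$ such that $Q_\nu(V_m).X\ge0$ for all $m$ and all strict partitions $\nu$ of $k$.
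\end{prop}

\begin{cor}\label{cor:nef}
We have $\Delta_\alpha^{(p)}(E).X\ge0$. If $M$ is symplectic, then $Q_\nu^{(p)}(E).X\ge0$.
\end{cor}

\begin{proof}
Put $q=p^{2m+1}$. For $r\ge1$ we have
$$
q^{-r}\ch_r(V_m)=\frac{1-p^{-2mr}}{p^r-1}\ch_r(E)+\frac m{q^r}\ch_r(K).
$$
Hence $q^{-k}f(V_m).X\to f^{(p)}(E).X$ as $m\to\infty$, for every $f\in\Lambda_k$.
\end{proof}

We prepare the proof of the proposition. Let $\xi$ be the coordinate on $\Aff^1$. On a perfect scheme over $\Aff^1$ we consider the sheaf of rings
$$
\calR=\varprojlim_N\ W(\calO)[t]/(p-[\xi]t,\ t^N),
$$
where $[\xi]$ is the Teichm\"uller lift.

\begin{lm}\label{lm:ring}
The following hold.
\begin{enumerate}
\item The element $t$ is not a zero divisor in $\calR$, and $\calR/t=\calO$. Where $\xi$ is invertible, $\calR=W(\calO)$ and $t=p/[\xi]$. On a scheme where $\xi=0$, we have $\calR=\calO[[t]]$.
\item Let $\calM$ be a locally free $\calR$-module of finite rank, and let $\calE$ be a quotient bundle of $\calM/t\calM$. Then $\ker(\calM\to\calE)$ is locally free, and its formation commutes with pullback.
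\end{enumerate}
\end{lm}

\begin{proof}
Suppose $ta=(p-[\xi]t)b$ in $W(\calO)[t]$. Then $p\,b(0)=0$, so $t$ divides $b$, and $p-[\xi]t$ divides $a$. Thus $t$ is not a zero divisor modulo $p-[\xi]t$, and this persists after $t$-adic completion. The rest of (1) is clear. For (2), choose a local basis of $\calM/t\calM$ whose first $s$ vectors span the kernel of the map to $\calE$. By completeness it lifts to a basis $e_1,\dots,e_h$ of $\calM$. Then $e_1,\dots,e_s,te_{s+1},\dots,te_h$ is a basis of the kernel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $n=2m$, $d=\rk E$ and $H=M/pM$.

\smallskip\emph{Step 1: a tower of lattices.}
We construct projective morphisms $Y_n\to\dots\to Y_0=X\times\Aff^1$ and locally free $\calR$-modules $\calM_i$ on $(Y_i)_\pf$, starting from $\calM_0=M\otimes_{W(\calO)}\calR$. We omit pullbacks from the notation. Given $\calM_{i-1}$, some Frobenius pullback of $\calM_{i-1}/t$ comes from a vector bundle on $Y_{i-1}$, and we let $Y_i$ be its Grassmann bundle of rank $d$ quotients. Since $F$ is an automorphism of any perfect scheme, $(Y_i)_\pf$ represents the functor of rank $d$ quotients of $\calM_{i-1}/t$ on perfect schemes over $Y_{i-1}$. Let $\calE_i$ be the universal quotient, and let $\calM_i=\ker(\calM_{i-1}\to\calE_i)$. On $(Y_n)_\pf$ we obtain a chain
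$$
\calM_0\supset\calM_1\supset\dots\supset\calM_n\supset t^n\calM_0,\qquad \calM_{i-1}/\calM_i=\calE_i .
$$

Let $M_i\subset M$ be the image of the $i$-th iterate $F^{i*}M\to M$ of $\varphi$. Then $pM_{i-1}\subset M_i$ and $M_{i-1}/M_i\cong F^{i*}E$. By Lemma~\ref{lm:ring}(1), this chain defines a section of $(Y_n)_\pf\to(Y_0)_\pf$ over the open set $\xi\ne0$. Let $Z\subset Y_n$ be the closure of its image, with the reduced structure. Then $Z$ is integral, and it is projective and flat over $\Aff^1$. Its fiber $Z_1$ over $\xi=1$ maps to $X$ by a finite universal homeomorphism, and $\calE_i=F^{i*}E$ there. By conservation of number \cite[Sec.~10.2]{Ful}, there is an integer $e>0$ such that
\begin{equation}\label{eq:conservation}
e\,f(V_m).X=f\bigl(\calE_1\oplus\dots\oplus\calE_n\oplus K^{\oplus m}\bigr).Z_0
\end{equation}
for all $f\in\Lambda_k$ and all vector bundles $K$ on $X_\pf$. Here $Z_0$ is the fiber over $\xi=0$, which is an effective $k$-cycle.

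\smallskip\emph{Step 2: the special fiber.}
On $(Z_0)_\pf$ we have $\calM_0=H[[t]]$, so all modules in the chain are $\calO$-modules. Therefore
$$
\calL:=\calM_n/t^n\calM_0\ \subset\ H[t]/t^n\cong H^{\oplus n}
$$
is a subbundle, and the quotient is an iterated extension of $\calE_1,\dots,\calE_n$.

Suppose that $M$ is symplectic. Then $\langle M_n,M_n\rangle\subset p^nW(\calO)$. So on $Z_\pf$ the pairing $\calM_n\times\calM_n\to\calR/t^n$ vanishes where $\xi\ne0$. The sheaf $\calR/t^n$ is an iterated extension of copies of $\calO$, and $Z$ is integral, so the pairing vanishes everywhere. Give $H[t]/t^n$ the symplectic form defined by the coefficient of $t^{n-1}$ in $\langle\ ,\ \rangle$. Then $\calL$ is isotropic of half the rank, hence Lagrangian. Grouping $Ht^i$ with $Ht^{n-1-i}$ identifies the ambient symplectic bundle with $(H\oplus H^\vee)^{\oplus m}$, with its standard form.

\smallskip\emph{Step 3: a map to a Grassmannian.}
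A vector bundle on a projective variety is a quotient of a sum of copies of $A^{-1}$, for a very ample $A$, and $A^{-1}$ is a subbundle of a trivial bundle. Applying this to a Frobenius pullback of $H$, we find subbundles $K_1\subset K_2\subset\calT$ of a trivial bundle on $X_\pf$ with $H=K_2/K_1$. They do not depend on $m$.

Put $K=(\calT/K_2)^{\oplus2}$. The preimage of $\calL$ in $K_2^{\oplus n}$ is a subbundle of the trivial bundle $\calT^{\oplus n}$, and the quotient is an iterated extension of the $\calE_i$ and $K^{\oplus m}$. After pullback by a power of $F$, this gives a morphism from $Z_0$ to a Grassmannian. Since $\Delta_\alpha(\calU)$ is nef, the right-hand side of \eqref{eq:conservation} is non-negative for $f=\Delta_\alpha$.

In the symplectic case consider the isotropic subbundle
$$
I=K_1\oplus\op{Ann}(K_2)\subset\calT\oplus\calT^\vee,
$$
for which $I^\perp/I=H\oplus H^\vee$, and put $K=I^\vee$. The preimage of $\calL$ in $(I^\perp)^{\oplus m}$ is a Lagrangian subbundle of the trivial symplectic bundle $(\calT\oplus\calT^\vee)^{\oplus m}$. Its quotient is again an iterated extension of the $\calE_i$ and $K^{\oplus m}$. This time we get a morphism to a Lagrangian Grassmannian, and \eqref{eq:conservation} is non-negative for $f=Q_\nu$.
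\end{proof}

\section{Extremal rays of $\Eff_k(\Sat)$}\label{sec:rays}

Let $B$ be the $2k$-th power of a supersingular elliptic curve. Its Frobenius kernel $B[F]\cong\alpha_p^{2k}$ is also the Frobenius kernel of the vector group $\op{Lie}B$. Let $Y$ be a variety and $\calS\subset\op{Lie}B\otimes\calO_Y$ a subbundle. The Frobenius kernel $G_\calS$ of the vector group $\calS$ is then a finite flat subgroup of $B\times Y$, and
$$
A_\calS=(B\times Y)/G_\calS
$$
is an abelian scheme over $Y$ with supersingular fibers.

\begin{lm}\label{lm:hodge}
The Hodge bundle of $A_\calS$ satisfies $f^{(p)}(\EE)=f(\calS^\vee)$ for all $f\in\Lambda$.
\end{lm}

\begin{proof}
The group $G_\calS$ is the kernel of two isogenies of smooth group schemes, namely $B\times Y\to A_\calS$ and $\calS\to F^*\calS$. Each of them computes the co-Lie complex of $G_\calS$. Hence $[\calO^{\oplus2k}]-[\EE]=[\calS^\vee]-[F^*\calS^\vee]$ in $K$-theory, and $\ch_r(\EE)=(p^r-1)\ch_r(\calS^\vee)$ for $r\ge1$.
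\end{proof}

\begin{lm}\label{lm:polarization}
There is a symplectic form on $\op{Lie}B$ such that, for the universal subbundle $\calS$ on the corresponding Lagrangian Grassmannian, $A_\calS$ has a principal polarization.
\end{lm}

\begin{proof}
The square of a supersingular elliptic curve has a polarization whose kernel is the Frobenius kernel, see \cite{MB81} and \cite[Sec.~3]{LO}. Taking products, we get a polarization $\eta$ of $B$ with kernel $B[F]$. It defines an alternating form on the covariant Dieudonn\'e module $\mathbb D$ of $B$. If $\mathbb D^\#\supset\mathbb D$ is the dual lattice, then $\mathbb D^\#/\mathbb D$ is the Dieudonn\'e module of $B[F]$. Up to a Frobenius twist this is the vector space $\op{Lie}B$, and $p\langle\ ,\ \rangle$ induces a symplectic form on it.

A subspace is Lagrangian exactly when its preimage in $\mathbb D^\#$ is self-dual, that is, when the corresponding subgroup of $\ker\eta$ is maximal isotropic. Since the Lagrangian Grassmannian is reduced, $G_\calS$ is a maximal isotropic subgroup scheme. So $\eta$ descends to a polarization of $A_\calS$ of degree one.
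\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Lemma~\ref{lm:boundary} and Corollary~\ref{cor:nef}.

For (2), multiply the family of Lemma~\ref{lm:polarization} by a fixed product of $g-2k$ supersingular elliptic curves. This gives a morphism $LG(k,2k)\to\calA_g$. It is finite, because $\lambda_1$ pulls back to the ample class $(p-1)c_1(\calS^\vee)$. By Lemma~\ref{lm:hodge} the classes $Q_\nu^{(p)}$ pull back to the Schubert classes. We let $S_\nu$ be the image of the $k$-dimensional Schubert variety dual to $Q_\nu(\calS^\vee)$.

By (1) and (2), $\calC_k(g)$ is the simplicial cone spanned by the $[S_\nu]$. Part (3) now follows from Proposition~\ref{prop:homology}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unpolarized}]
The $\Delta_\alpha^{(p)}$ are non-negative by Corollary~\ref{cor:nef}. Conversely, write $f=\sum a_\alpha\Delta_\alpha^{(p)}$ and consider $A_\calS$ over $G(k,2k)$. By Lemma~\ref{lm:hodge}, the values of $f(\EE)$ on the $k$-dimensional Schubert varieties are the coefficients $a_\alpha$.
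\end{proof}

\section{The curvature of the Hodge bundle}\label{sec:curvature}

From now on $\Bbbk=\CC$. Suppose that a subvariety of $\oa$ lies in the boundary. On a normal generically finite cover, the toric part of the generic fiber extends to a split subtorus of the semi-abelian scheme \cite[Props.~I.2.7 and I.2.9]{FC}. Dividing by it does not change the Chern classes of $\EE$. After lowering $g$, it is therefore enough to consider the following situation:
\begin{equation}\label{eq:setup}
\parbox{0.85\textwidth}{$X$ is a smooth projective variety of dimension $k$ with a morphism to a level cover of $\oa$, and the preimage $D$ of the boundary is a simple normal crossing divisor, possibly empty.}
\end{equation}
We put $L=\lambda_1$. Let $\Theta$ be $\frac i{2\pi}$ times the curvature of the Hodge metric on $\EE$, and let $\omega=\op{tr}\Theta$. The bundle $\EE$ is nef, $L$ is semiample, and the Chern numbers of $\EE$ are the integrals over $X\setminus D$ of the corresponding Chern forms, see \cite{Mum} and \cite[Sec.~5]{Kol}. In particular they all vanish unless $X\setminus D\to\calA_g$ is generically finite onto its image. We assume this, so that $L^k>0$. For a function $u$ on $X$ we write $\op{av}(u)=\int u\,\omega^k/L^k$.

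At a point of Siegel space put $V=\EE^\vee$. The tangent space is $\Sym^2V$, the space of quadratic forms on $\EE$. Up to one positive constant,
\begin{equation}\label{eq:curvature}
\langle\Theta\phi,\phi\rangle(q,\bar q)=\|q(\phi,\cdot)\|^2\qquad(\phi\in\EE,\ q\in\Sym^2V).
\end{equation}
There is an orthogonal decomposition into Schur functors \cite[I.5 and I.8]{Mac}
$$
\textstyle\bigwedge^k\Sym^2V=\bigoplus_\nu\mathbb S_{\hat\nu}V .
$$
Here $\nu$ runs through the strict partitions of $k$, and $\hat\nu=(\nu_1,\nu_2,\dots\mid\nu_1-1,\nu_2-1,\dots)$ in Frobenius notation. The diagram $\hat\nu$ has $\nu_1$ rows. We write $v=\sum v_\nu$ for the decomposition of a vector.

At a general point of $X$, let $v$ be a unit Pl\"ucker vector of the tangent space $P\subset\Sym^2V$ of $X$. By \eqref{eq:chevalley} we have $\lambda_1^k=\sum d_\nu Q_\nu$ with all $d_\nu>0$.

\begin{lm}\label{lm:kostant}
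We have $d_\nu\,Q_\nu.X/L^k=\op{av}\|v_\nu\|^2$. In particular $\calC_k(g)\subseteq\Sigma_k$.
\end{lm}

\begin{proof}
At a base point, the Chern forms of $\EE$ on Siegel space agree with those of $\calS^\vee$ on the compact dual $LG(g,2g)$. By Kostant's theorem \cite{Kos}, see also \cite{Bry}, the invariant form representing the Schubert class $Q_\nu$ is a positive multiple of the Hermitian form $\|v_\nu\|^2$. The identities $\sum d_\nu Q_\nu=\lambda_1^k$ and $\sum\|v_\nu\|^2=\|v\|^2$ determine the multiple, so that $d_\nu Q_\nu(\Theta)|_P=\|v_\nu\|^2\omega^k|_P$. Now integrate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}(1)]
The strict partitions of $k\le4$ are $(k)$ and, for $k=3,4$, also $(k-1,1)$. We realize each ray in some genus at most $k+1$; one can then multiply by a fixed abelian variety.

The unimodular Hermitian lattice $\ZZ[i]^{k,1}$ defines a $k$-dimensional ball quotient in $\calA_{k+1}$. Its tangent spaces are of the form $xV'$, where $V=\CC x\oplus V'$. The group $\op{GL}(V')$ acts on the Pl\"ucker vector by the determinant. This character occurs in $\mathbb S_{\hat\nu}V$ only if $\hat\nu$ has at least $k$ rows. So $v=v_{(k)}$, and we get the ray $(k)$.

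For $k=3,4$ we have $\dim\calA_{k-1}\ge k$. The class $Q_k=\lambda_k$ vanishes in genus $k-1$, so the closure of any $k$-dimensional subvariety of $\calA_{k-1}$ gives the ray $(k-1,1)$.
\end{proof}

For a torsion-free sheaf $N$ on $X$ we put $\deg N=c_1(N)L^{k-1}/L^k$, so that $\deg\EE=1$. Let $N\subset\EE$ be a saturated subsheaf. At a general point write $V=V_N\oplus V'$, where $V'$ is the annihilator of $N$ and $V_N$ is its orthogonal complement. We grade all tensor constructions on $V$ by the degree in $V_N$, and denote by $w_N$ the operator that multiplies by this degree.

\begin{lm}\label{lm:degree}
If $N$ has rank $r$, then
$$
\deg N\le\frac1{2k}\op{av}\langle w_Nv,v\rangle\le\frac12+\frac{r(r+1)}{4k}.
$$
\end{lm}

\begin{proof}
After blowing up, we may assume that $N$ is a subbundle. Let $\beta$ be the trace of the diagonal block of $\Theta$ belonging to $N$. The curvature of the quotient metric on $\det(\EE/N)$ is at least $\omega-\beta\ge0$. The Hodge metric is bounded below in a local frame of $\EE$ near $D$. So this curvature and $\omega$ extend to closed positive currents in the nef classes $c_1(\EE/N)$ and $L$. The mass on $X\setminus D$ of a product of such currents is at most the intersection number of their classes \cite[Sec.~1]{BEGZ}. Hence
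$$
c_1(\EE/N)L^{k-1}\ge\int(\omega-\beta)\wedge\omega^{k-1},\qquad\text{that is,}\qquad c_1(N)L^{k-1}\le\int\beta\wedge\omega^{k-1}.
$$
By \eqref{eq:curvature}, $\beta$ is given by the operator $\frac12w_N$ on $\Sym^2V$ with respect to the metric $\omega$. Taking the trace over $P$ gives $\beta\wedge\omega^{k-1}=\frac1{2k}\langle w_Nv,v\rangle\,\omega^k$, which is the first inequality. On $\Sym^2V$ the operator $w_N$ has eigenvalues $0,1,2$, the last with multiplicity $r(r+1)/2$. So on $\bigwedge^k\Sym^2V$ it is at most $k+r(r+1)/2$.
\end{proof}

\section{A destabilizing line bundle}\label{sec:line}

We keep the setting \eqref{eq:setup}. Let $s(E)=1/c(E^\vee)$ be the Segre class, so that $s_j(\EE)=\lambda_j$. We first bound Segre numbers by slopes. The argument is the one behind the Le Potier--Simpson estimate \cite[Sec.~3.3]{HL}.

\begin{lm}\label{lm:segre}
Let $E$ be a nef bundle of rank $r$ on $X$, and let $\mu_1\ge\dots\ge\mu_r\ge0$ be its Harder--Narasimhan slopes for the degree defined above, listed with multiplicity. Then for $1\le j\le k$
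$$
s_j(E)L^{k-j}\le h_j(\mu_1,\dots,\mu_r)\,L^k,
$$
where $h_j$ is the complete symmetric polynomial. In particular, if $\mu_1\le c$ and $\deg E\le3c$, then $s_j(E)L^{k-j}\le\binom{j+2}2c^jL^k$.
\end{lm}

\begin{proof}
For $a$ large and divisible, $A=aL$ defines a birational morphism to a normal variety. Let $X=X_k\supset\dots\supset X_1=C$ be cut out by general members of $|A|$. The curve $C$ lies in the locus where this morphism is an isomorphism. By Flenner's theorem \cite[Thm.~7.1.1]{HL} we may assume that the Harder--Narasimhan filtration of $E$ restricts to that of $E|_C$. Filtering sections by their order of vanishing along the flag gives
$$
h^0(X_j,\Sym^mE)\le\sum_{n_1,\dots,n_{j-1}\ge0}h^0\bigl(C,\Sym^mE\otimes\calO(-nA)\bigr),\qquad n=\textstyle\sum n_i .
$$
The slopes of the bundle on the right, for the usual degree on $C$, are $A^k(\mathbf m\cdot\mu/a-n)$. Here $\mathbf m$ runs through the vectors in $\ZZ_{\ge0}^r$ with sum $m$. A semistable bundle of slope $\sigma$ on a curve has at most $\max(0,\sigma+1)$ times its rank independent sections. Summing first over the $n_i$ and then over $\mathbf m$, we obtain
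\begin{align*}
h^0(X_j,\Sym^mE)&\le\sum_{\mathbf m}\Bigl(\frac{A^k}{a^j}\,\frac{(\mathbf m\cdot\mu)^j}{j!}+O(m^{j-1})\Bigr)\\
&=a^{k-j}L^k\,h_j(\mu)\,\frac{m^{r-1+j}}{(r-1+j)!}+O(m^{r-2+j}).
\end{align*}
Since $E$ is nef, the left-hand side has the same expansion with leading coefficient $a^{k-j}s_j(E)L^{k-j}$. This proves the first claim.

Under the last hypothesis, $\sum_i\mu_i^e\le3c^e$ for all $e\ge1$. As $h_j$ is a polynomial with positive coefficients in the power sums, $h_j(\mu)\le h_j(c,c,c)=\binom{j+2}2c^j$.
\end{proof}

\begin{prop}\label{prop:line}
Suppose that $k\ge20$ and
\begin{equation}\label{eq:large}
\lambda_{12}L^{k-12}>\tfrac45\,2^{-12}L^k .
\end{equation}
Then $\EE$ has a saturated subsheaf $N$ of rank one with $\deg N>\frac13$, such that the Kodaira--Spencer map $\Sym^2\EE\to\Omega^1_X(\log D)$ vanishes on $N^{\otimes2}$.
\end{prop}

\begin{proof}
Let $\mu_1\ge\mu_2\ge\cdots$ be the slopes of $\EE$; their sum is $1$. If $\mu_1\le\frac13$, then Lemma~\ref{lm:segre} gives $\lambda_{12}L^{k-12}\le91\cdot3^{-12}L^k$. This contradicts \eqref{eq:large}, since $91\,(2/3)^{12}<0.71$. So $\mu_1>\frac13$.

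By Lemma~\ref{lm:degree} and $k\ge20$, a subsheaf of rank $2$ has degree at most $\frac{23}{40}$, and one of rank $3$ has degree at most $\frac{13}{20}$. The first step $N$ of the Harder--Narasimhan filtration has rank at most $2$, and rank $2$ would give degree more than $\frac23$. Thus $N$ has rank one. Suppose $\mu_2>\frac14$. Then the second step has rank $2$ or $3$, and degree more than $\frac7{12}$ or $\frac56$ respectively. Both are impossible, so $\mu_2\le\frac14$.

After blowing up we may assume that $N$ is a subbundle. The quotient $E'=\EE/N$ is nef, has slopes at most $\frac14$, and has degree less than $\frac23$. Writing $s_j'=s_j(E')$, Lemma~\ref{lm:segre} gives
\begin{equation}\label{eq:small}
s'_{11}L^{k-11}+s'_{12}L^{k-12}\le(78\cdot4^{-11}+91\cdot4^{-12})L^k<\lambda_{12}L^{k-12}.
\end{equation}
We write $N$ also for $c_1(N)$. Multiplicativity of Segre classes gives $s_j'=\lambda_j-N\lambda_{j-1}$, and hence
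$$
N\lambda_{11}=\lambda_{12}-s'_{12},\qquad N^2\lambda_{10}=\lambda_{12}-s'_{12}-Ns'_{11}.
$$
Since $E'$ and $L-N=c_1(E')$ are nef, we have $Ns'_{11}L^{k-12}\le s'_{11}L^{k-11}$. So \eqref{eq:small} implies
\begin{equation}\label{eq:big}
N\lambda_{11}L^{k-12}>0,\qquad N^2\lambda_{10}L^{k-12}>0 .
\end{equation}

Let $\zeta$ be the tautological class on the bundle $\PP(\EE)$ of rank one quotients. It is nef, and $\zeta^{g-1+j}$ pushes forward to $\lambda_j$. Let $T\subset\PP(\EE)$ be a general complete intersection of very ample divisors, $g+9$ of them with class close to the ray of $\zeta$, and $k-12$ of them with class close to the ray of $L$. Then $T$ is a smooth surface, on which the preimage $D_T$ of $D$ has simple normal crossings. By \eqref{eq:big} we have $N^2.T>0$ and $N\zeta.T>0$, so $N|_T$ is big.

By the Bogomolov--Sommese theorem \cite[Cor.~6.9]{EV92}, $\Omega^1_T(\log D_T)$ contains no big line bundle. So the map $N^{\otimes2}|_T\to\Omega^1_T(\log D_T)$ is zero. The surfaces $T$ pass through a general point of $\PP(\EE)$ with a general tangent plane. It follows that $N^{\otimes2}\to\Omega^1_X(\log D)$ is zero.
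\end{proof}

\section{A Schubert class that is not pseudoeffective}\label{sec:gap}

We now show that the line bundle just found cannot exist if the class of $X$ is close to the ray $\tau=(k-1,1)$. Note that $\hat\tau=(k,3,1^{k-3})$.

Let $V=\CC x\oplus V'$ be an orthogonal decomposition of a Hermitian vector space. We call $v\in\bigwedge^k\Sym^2V$ \emph{admissible} if it is decomposable and lies in $\bigwedge^k(xV'\oplus\Sym^2V')$. We write $v_{\ge3}$ for the part of $v$ of degree at least $3$ in $x$.

\begin{lm}\label{lm:linear}
Let $k\ge5$. If $v$ is admissible and $v=v_\tau$, then $v_{\ge3}=0$.
\end{lm}

\begin{proof}
Suppose that the top degree of $v$ in $x$ is $m\ge3$. The part of top degree is again admissible and again lies in $\mathbb S_{\hat\tau}V$. We may thus assume that $v$ is the Pl\"ucker vector of
$$
P=xU\oplus P_0,\qquad U\subset V',\quad P_0\subset\Sym^2V',\quad\dim U=m .
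$$

First let $\dim P_0\le1$. Consider the equivariant map
$$
\textstyle\bigwedge^k\Sym^2V\to\Sym^kV\otimes\bigwedge^kV,\qquad q_1\wedge\dots\wedge q_k\mapsto dq_1\wedge\dots\wedge dq_k .
$$
It kills $v$, because $\hat\tau$ has $k-1$ rows, while all constituents of the target have at least $k$ rows. On the other hand, for a basis $u_i$ of $U$ the differentials $d(xu_i)$ are generically independent. The vector field that gives $x$ weight $1$ and $V'$ weight $-1$ kills each $xu_i$, but does not kill a nonzero element of $P_0$. So the image of $v$ is nonzero, a contradiction.

Now let $\dim P_0\ge2$. Choose subspaces $U_3\subset U$ and $P_2\subset P_0$ of dimensions $3$ and $2$. Map $V$ to $\CC^3$ by sending $x$ to a nonzero vector $e$ and using a general linear map on $V'$. Then $xU_3$ maps isomorphically to $e\,\CC^3$. Also $P_2$ injects into $\Sym^2(\CC^3/\CC e)$, since two non-proportional quadratic forms remain so on a general two-dimensional subspace. Thus the five-dimensional space $xU_3\oplus P_2$ injects into $\Sym^2\CC^3$. As $\bigwedge^5\Sym^2\CC^3=\mathbb S_{(4,4,2)}\CC^3$, its Pl\"ucker vector has a nonzero component in $\mathbb S_{(4,4,2)}V$. This Pl\"ucker vector is a contraction of $v$. Therefore comultiplication in the exterior algebra induces a nonzero equivariant map
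$$
\textstyle\mathbb S_{\hat\tau}V\to\mathbb S_{(4,4,2)}V\otimes\bigwedge^{k-5}\Sym^2V .
$$
By the Littlewood--Richardson rule, $(k,3,1^{k-3})$ must then contain $(4,4,2)$, which it does not.
\end{proof}

We need a quantitative form of this lemma that is uniform in $\dim V$.

\begin{lm}\label{lm:uniform}
For $k\ge5$ there is a constant $\kappa>0$, depending only on $k$, such that all admissible $v$ satisfy
$$
\|v_{\ge3}\|^2\le\tfrac14\|v\|^2+\kappa\,\|v-v_\tau\|^2 .
$$
\end{lm}

\begin{proof}
Put $c=(4k)^{2k}$. For $V'=\CC^{2k}$ the admissible unit vectors form a compact set. So by Lemma~\ref{lm:linear} there is a $\kappa_0>0$ such that
\begin{equation}\label{eq:compact}
\|u_{\ge3}\|^2\le\tfrac1{4c}\|u\|^2+\kappa_0\|u-u_\tau\|^2
\end{equation}
for all admissible $u$ in this case.

For arbitrary $V'$, let $A:V'\to\CC^{2k}$ have independent standard complex Gaussian entries, and extend it by $Ax=x$. By Wick's formula, the expectation of $(A^*A)^{\otimes n}$ on $V'^{\otimes n}$ is $\sum_{\sigma\in S_n}(2k)^{\#\text{cycles}(\sigma)}\sigma$. This element acts on the isotypic part of shape $\alpha$ by $\prod_{(i,j)\in\alpha}(2k+j-i)$, which lies between $1$ and $c$ for $n\le2k$. Now $V^{\otimes2k}$ is an orthogonal sum of such tensor powers. Hence for every $y\in\bigwedge^k\Sym^2V\subset V^{\otimes2k}$, the expectation of $\|Ay\|^2$ lies between $\|y\|^2$ and $c\|y\|^2$.

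The map $A$ preserves admissibility and commutes with $v\mapsto v_{\ge3}$ and $v\mapsto v_\tau$. Applying \eqref{eq:compact} to $u=Av$ and taking expectations gives the claim with $\kappa=c\kappa_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}(2)]
The class on the left of \eqref{eq:gap} is $Q_k+Q_{3,2}\lambda_1^{k-5}$. Every strict partition of $k$ other than $(k)$ and $\tau$ contains $(3,2)$. So by \eqref{eq:chevalley} this class is a combination of all the $Q_\nu$ with $\nu\ne\tau$, with positive coefficients. In particular it vanishes on the ray $\tau$. By Lemma~\ref{lm:kostant} it remains to bound
$$
\delta(X):=\op{av}\|v-v_\tau\|^2=\sum_{\nu\ne\tau}d_\nu\,Q_\nu.X/L^k
$$
below by a positive constant depending only on $k$, for $X$ as in \eqref{eq:setup} with $L^k>0$.

For $2\le j<k$ there are $k-j$ ways to pass from $(j)$ to $\tau$ by adding boxes, and exactly one step of each starts a new row. So the coefficient of $Q_\tau$ in $\lambda_j\lambda_1^{k-j}$ is $(k-j)2^{k-j-1}$. Since $\lambda_1^2=2\lambda_2$, this gives $d_\tau=(k-2)2^{k-2}$. On the ray $\tau$ we therefore have
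$$
\frac{\lambda_{12}\lambda_1^{k-12}}{\lambda_1^k}=2^{-11}\,\frac{k-12}{k-2}\ \ge\ \tfrac89\,2^{-12}.
$$
Hence there is a $\delta_k>0$, depending only on $k$, such that $\delta(X)<\delta_k$ implies \eqref{eq:large}.

Assume $\delta(X)<\delta_k$, and let $N$ be given by Proposition~\ref{prop:line}. At a general point write $V=\CC x\oplus V'$ with $\CC x=V_N$. The vanishing of the Kodaira--Spencer map on $N^{\otimes2}$ says that no tangent vector of $X$ involves $x^2$. So $v$ is admissible, and its degree in $x$ is at most $k$. Lemmas~\ref{lm:degree} and~\ref{lm:uniform} now give
$$
\frac13<\deg N\le\frac1{2k}\op{av}\bigl(2+k\|v_{\ge3}\|^2\bigr)\le\frac1{20}+\frac18+\frac\kappa2\,\delta(X).
$$
Thus $\delta(X)>1/(4\kappa)$. In all cases $\delta(X)\ge\min(\delta_k,1/(4\kappa))$, which proves the theorem.
\end{proof}

\section{Further questions and directions}\label{sec:further}

\begin{rem}[The complex cone]
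We have not determined the stable cone over $\CC$ for any $k\ge5$. For $5\le k\le19$ we do not know whether its closure is $\Sigma_k$. The first case is the ray $(4,1)$. On this ray $\lambda_j\lambda_1^{5-j}\le\lambda_1^5/j!$ for all $j$, so Lemma~\ref{lm:segre} produces no destabilizing subsheaf, and another idea is needed. It would also be interesting to find the best constant in \eqref{eq:gap}.
\end{rem}

\begin{rem}[Small genus]
The inequalities of Theorem~\ref{thm:main}(1) hold in every genus, but we have shown that they suffice only for $g\ge2k$. The supersingular locus has dimension $\lfloor g^2/4\rfloor$ by \cite{LO}, so for larger $k$ the extremal rays must have another source.
\end{rem}

\begin{rem}[The perfect cone compactification]
The cones on $\Perf$ considered in \cite{GH} map onto the cones studied here, but they also involve the boundary, and we do not determine them. In characteristic $p$, the main theorem and the nefness of $12\lambda_1-\partial\Perf$, proved in \cite{SB}, show that all products $Q_\nu^{(p)}(12\lambda_1-\partial\Perf)^j$ are nef. One can ask which further nef classes are needed for large $g$, and whether finitely many suffice in each codimension.
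\end{rem}

\begin{thebibliography}{BEGZ10}

\bibitem[Ale22]{Ale} T.~Alexandre. Positivity, plethysm and hyperbolicity of Siegel varieties in positive characteristic. arXiv:2206.05804.

\bibitem[Ban23]{Bando} K.~Bando. Derived Satake category and affine Hecke category in mixed characteristics. arXiv:2310.16244.

\bibitem[BBM82]{BBM} P.~Berthelot, L.~Breen, and W.~Messing. {\em Th\'eorie de Dieudonn\'e cristalline II}. Lecture Notes in Math. 930, Springer, 1982.

\bibitem[BS17]{BS} B.~Bhatt and P.~Scholze. Projectivity of the Witt vector affine Grassmannian. {\em Invent. Math.}, 209:329--423, 2017.

\bibitem[Bog78]{Bog} F.~Bogomolov. Holomorphic tensors and vector bundles on projective manifolds. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 42:1227--1287, 1978.

\bibitem[BEGZ10]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi. Monge--Amp\`ere equations in big cohomology classes. {\em Acta Math.}, 205:199--262, 2010.

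\bibitem[Bry00]{Bry} R.~Bryant. Rigidity and quasi-rigidity of extremal cycles in Hermitian symmetric spaces. arXiv:math/0006186.

\bibitem[CL83]{CL83} R.~Charney and R.~Lee. Cohomology of the Satake compactification. {\em Topology}, 22:389--423, 1983.

\bibitem[CL17]{CL17} J.~Chen and E.~Looijenga. The stable cohomology of the Satake compactification of $\calA_g$. {\em Geom. Topol.}, 21:2231--2241, 2017.

\bibitem[Che26]{Cheng} H.~Cheng. Positivity of Hodge bundles and rigidity of modular morphisms in positive characteristic. arXiv:2612.10067.

\bibitem[CG24]{CG} S.~Cooper and W.~Goldring. Hodge--Chern classes and strata-effectivity in tautological rings. arXiv:2404.05727.

\bibitem[EV92]{EV92} H.~Esnault and E.~Viehweg. {\em Lectures on vanishing theorems}. DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[EV02]{EV02} H.~Esnault and E.~Viehweg. Chern classes of Gauss--Manin bundles of weight 1 vanish. {\em $K$-Theory}, 26:287--305, 2002.

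\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai. {\em Degeneration of abelian varieties}. Springer, 1990.

\bibitem[Ful98]{Ful} W.~Fulton. {\em Intersection theory}. Second edition, Springer, 1998.

\bibitem[FL83]{FL} W.~Fulton and R.~Lazarsfeld. Positive polynomials for ample vector bundles. {\em Ann. of Math.}, 118:35--60, 1983.

\bibitem[vdGH23]{vdGH} G.~van der Geer and S.~Harashita. The cycle class of the supersingular locus of principally polarized abelian varieties. arXiv:2307.14393.

\bibitem[GP02]{GP} M.~Goresky and W.~Pardon. Chern classes of automorphic vector bundles. {\em Invent. Math.}, 147:561--612, 2002.

\bibitem[GH22]{GH} S.~Grushevsky and K.~Hulek. On the cone of effective surfaces on $\overline{\calA}_3$. {\em Mosc. Math. J.}, 22, 2022.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn. {\em The geometry of moduli spaces of sheaves}. Second edition, Cambridge Univ. Press, 2010.

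\bibitem[Kat89]{Kato} K.~Kato. Logarithmic structures of Fontaine--Illusie. In {\em Algebraic analysis, geometry, and number theory}, pages 191--224. Johns Hopkins Univ. Press, 1989.

\bibitem[KS03]{KS} S.~Keel and L.~Sadun. Oort's conjecture for $A_g\otimes\CC$. {\em J. Amer. Math. Soc.}, 16:887--900, 2003.

\bibitem[Kol87]{Kol} J.~Koll\'ar. Subadditivity of the Kodaira dimension: fibers of general type. In {\em Algebraic geometry, Sendai, 1985}, Adv. Stud. Pure Math. 10, pages 361--398. North-Holland, 1987.

\bibitem[Lan12]{Lan} K.-W.~Lan. Toroidal compactifications of PEL-type Kuga families. {\em Algebra Number Theory}, 6:885--966, 2012.

\bibitem[LO98]{LO} K.-Z.~Li and F.~Oort. {\em Moduli of supersingular abelian varieties}. Lecture Notes in Math. 1680, Springer, 1998.

\bibitem[Mac95]{Mac} I.~G.~Macdonald. {\em Symmetric functions and Hall polynomials}. Second edition, Oxford Univ. Press, 1995.

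\bibitem[MP19]{MP} K.~Madapusi Pera. Toroidal compactifications of integral models of Shimura varieties of Hodge type. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 52:393--514, 2019.

\bibitem[MB81]{MB81} L.~Moret-Bailly. Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, I and II. {\em Ast\'erisque}, 86:109--140, 1981.

\bibitem[MB85]{MB85} L.~Moret-Bailly. Pinceaux de vari\'et\'es ab\'eliennes. {\em Ast\'erisque}, 129, 1985.

\bibitem[Mum77]{Mum} D.~Mumford. Hirzebruch's proportionality theorem in the non-compact case. {\em Invent. Math.}, 42:239--272, 1977.

\bibitem[Pra91]{Pra} P.~Pragacz. Algebro-geometric applications of Schur $S$- and $Q$-polynomials. In {\em Topics in invariant theory}, Lecture Notes in Math. 1478, pages 130--191. Springer, 1991.

\bibitem[RS20]{RS} D.~R\"ossler and S.~Schr\"oer. Moret-Bailly families and non-liftable schemes. arXiv:2006.16775.

\bibitem[SB06]{SB} N.~Shepherd-Barron. Perfect forms and the moduli space of abelian varieties. {\em Invent. Math.}, 163:25--45, 2006.

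\bibitem[Yua18]{Yuan} X.~Yuan. Positivity of Hodge bundles of abelian varieties over some function fields. arXiv:1808.03960.

\bibitem[Zhu17]{Zhu} X.~Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. {\em Ann. of Math.}, 185:403--492, 2017.

\end{thebibliography}

\end{document}
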